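\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[titletoc]{appendix}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ex}{\mathrm{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The marginal stability speed of crystal growth for the square phase
field crystal and Swift--Hohenberg equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the speed at which a crystalline pattern, started from a localized
nucleus, invades an unstable liquid. Dee and Langer predicted in 1983 that this
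speed is the linear spreading speed $c_*$. We prove their prediction for the
Swift--Hohenberg equation in dimensions $d\le3$, at every distance from onset
and for every nonzero compactly supported initial datum in $H^2$. The set on
which the solution has reached a fixed positive amplitude by time $T$ converges,
after division by $T$, to the ball of radius $c_*$. For the square phase field
crystal (SPFC) equation and a dense class of nuclei of arbitrary size, we prove
that growth slower than $c_*$ is impossible, and that the same shape theorem
holds near onset. The analysis uses no comparison principle and no information
on the existence or stability of fronts. It rests on a holomorphic amplitude
attached to the leading edge, on a linear estimate that excludes fronts of small
amplitude, and on a weighted $H^{-1}$ estimate for the 4-Laplacian term with no
loss in the growth rate.
\end{abstract}

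\section{Introduction}

The phase field crystal approach \cite{elder02} describes a solid by a density
field that oscillates on the atomic scale. Its free energy is
\[
E_{\rm pfc}(u)=\int\Big\{\frac14u^4-\frac\varepsilon2u^2
+\frac12\big((1+\Delta)u\big)^2\Big\}dx ,\qquad \varepsilon>0,
\]
and the $L^2$ gradient flow of this energy is the Swift--Hohenberg (SH) equation
\cite{swift77}
\begin{equation}\label{SH}
\partial_tu=\varepsilon u-(1+\Delta)^2u-u^3 .
\end{equation}
Square lattices are favored if $u^4$ is replaced by the fourth power of the
gradient \cite{golovin03}. The $H^{-1}$ gradient flow of the resulting energy
$E_{\rm spfc}$ is the square phase field crystal (SPFC) equation
\begin{equation}\label{SPFC}
\partial_t\phi=\Delta\big(a\phi+2\Delta\phi+\Delta^2\phi
-\nabla\cdot(|\nabla\phi|^2\nabla\phi)\big),\qquad a=1-\varepsilon\in(0,1).
\end{equation}
Second order energy stable schemes for \eqref{SPFC} were analyzed by Cheng, Wang
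and Wise \cite{cheng19} and by Wang, Huang and Wang \cite{whw}. These schemes are
meant for long simulations of crystal growth, for instance from a nucleation
site. Their error estimates concern a fixed box and a fixed final time, and so
they do not describe the growth itself. In both equations the liquid state $0$
is unstable, and the first question about a nucleus is how fast the crystal
spreads from it.

The expected answer is the marginal stability conjecture of Dee and Langer
\cite{dee83,benjacob85}, which was formulated with \eqref{SH} as a basic example.
It asserts that the nonlinear pattern advances at the speed $c_*$ with which
localized disturbances spread in the linearized equation; see \cite{saarloos03}
for a review, and \cite{archer12,galenko11} for its use in phase field crystal
models. For scalar second order equations such statements follow from the
comparison principle \cite{aronson78}. For \eqref{SH} on the line, modulated
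fronts were constructed near onset in \cite{collet86,eckmann91}, and the
stability of fronts faster than $c_*$ was studied in \cite{eckmann02}. Collet and
Eckmann \cite{collet02} proved that localized solutions cannot spread faster than
$c_*$. More recently, Avery and Scheel \cite{avery22} proved the conjecture for
rigidly propagating fronts, under spectral assumptions and for open classes of
steep data, and the stability of a pattern-forming front of the FitzHugh--Nagumo
system was established in \cite{avery23}. We know of no earlier proof that
localized solutions of \eqref{SH} or \eqref{SPFC} spread as fast as $c_*$.

In this article we prove this lower bound, together with the matching upper bound
for \eqref{SPFC} near onset. There are three difficulties. First, the solution
changes sign, so the nonlinear term might cancel the linear tail that is supposed
to pull the front. We encode that tail in a holomorphic function $A(z)$. For
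\eqref{SH} we show that $A\equiv0$ would force the solution to vanish in a half
space, which is impossible. For \eqref{SPFC} we compute the asymptotics of $A$
from the edge of the nucleus. Second, a nonzero tail only shows that the solution
has size at least $\ex^{-o(t)}$ near $|x|=c_*t$. To reach a fixed amplitude, we
prove a linear estimate which says that a small nonlinear term cannot sustain a
front. Third, the 4-Laplacian term has no sign in exponentially weighted $H^{-1}$
norms. We estimate it in a weighted $L^4$ space, where the defect comes from long
waves only, and absorb this defect by the linear damping of those waves.

The article is organized as follows. Section~\ref{sec:main} reviews the
linearized problem and states the results. Global bounds and the upper estimate
for the speed are derived in Section~\ref{sec:upper}. The leading edge is
analyzed in Section~\ref{sec:edge}, and the lower estimate is proved in
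Section~\ref{sec:lower}. Section~\ref{sec:conclusion} contains concluding
remarks.

\section{The linear spreading speed and the main results}\label{sec:main}

\subsection{Review of the linearized problem}

We work on $\R^d$ with $d\le3$. The letter $e$ always denotes a unit vector, and
$\|\cdot\|_p$ is the $L^p$ norm. Both equations have the form
\begin{equation}\label{eq}
\partial_tv=\Lambda v+QF(v),\qquad \Lambda=P(\Delta),\qquad F(v)=|v|^2v,
\end{equation}
with
\[
\begin{array}{llll}
\text{SH:}& v=u,& P(\zeta)=\varepsilon-(1+\zeta)^2,& Q=-1,\\[2pt]
\text{SPFC:}& v=\nabla\phi,& P(\zeta)=\zeta^3+2\zeta^2+a\zeta,&
Q=-\Delta\nabla\nabla\cdot .
\end{array}
\]
For $z\in\C^d$ let $\lambda(z)=P(z\cdot z)$, where $z\cdot z=\sum z_j^2$, and let
$Q(z)$ be the symbol of $Q$. The transforms $V(z,t)=\int\ex^{z\cdot x}v\,dx$ and
$\hat F(z,t)=\int\ex^{z\cdot x}F(v)\,dx$ satisfy
\begin{equation}\label{ode}
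\partial_tV=\lambda(z)V+Q(z)\hat F .
\end{equation}
The linear growth rate in the weight $\ex^{\eta e\cdot x}$ and the linear
spreading speed are
\begin{equation}\label{cstar}
\omega(\eta)=\max_{k\in\R^d}\re\lambda(\eta e+\ii k),\qquad
c_*=\min_{\eta>0}\frac{\omega(\eta)}{\eta}.
\end{equation}
The following elementary facts are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:symbol}
\textup{(i)} For $\eta>0$ the maximum in \eqref{cstar} is attained at
$\pm k(\eta)e$, where $k(\eta)>0$ is continuous. The function $\omega$ is
positive and smooth. The quotient $\omega(\eta)/\eta$ has a unique minimizer
$\eta_*$ and is strictly increasing on $[\eta_*,\infty)$.

\textup{(ii)} For SH, $\omega(\eta)=\varepsilon+4\eta^2+8\eta^4$ and
\[
c_*=\frac{4}{3\sqrt3}\big(2+\sqrt{1+6\varepsilon}\big)
\big(\sqrt{1+6\varepsilon}-1\big)^{1/2}.
\]
If $\Gamma\ge\varepsilon$, each point of $\{k:\re\lambda(\eta e+\ii k)>\Gamma\}$
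can be joined within this set to one of the points $\pm k(\eta)e$.

\textup{(iii)} For SPFC, $\omega(\eta)/\eta^6$ and $k(\eta)/\eta$ have positive
limits as $\eta\to\infty$. As $\varepsilon\to0$ we have $\eta_*\to0$,
$c_*\sim4\sqrt\varepsilon$ and $\zeta_*:=(\eta_*+\ii k(\eta_*))^2\to-1$. Put
$q_*(\zeta)=(1-\zeta/\zeta_*)(1-\zeta/\bar\zeta_*)$. There are absolute constants
$c,c_0>0$ such that, for small $\varepsilon$ and $z=\eta_*e+\ii k$,
\begin{equation}\label{gap}
\omega(\eta_*)-\re\lambda(z)\ge
\begin{cases}
c\,(\eta_*^2+|k|^2),&|k|\le c_0,\\
c\,|q_*(z\cdot z)|^2(1+|k|)^{-8},&|k|\ge c_0 .
\end{cases}
\end{equation}
\end{prop}

We use the norms $[v]_{\eta,e}=\|\ex^{\eta e\cdot x}v\|_{H^2}$ and
$[v]_\eta=\sup_e[v]_{\eta,e}$. Since $H^2$ is an algebra,
\begin{equation}\label{algebra}
[F(v)]_{\eta,e}+\|\ex^{\eta e\cdot x}F(v)\|_1\le C[v]_{\eta/3,e}^3 ,
\end{equation}
with $C$ independent of $\eta$. For $|k|\ge C(1+\eta)$ we have
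$\re\lambda(\eta e+\ii k)\le-c|k|^{2\deg P}$. Hence, in $L^2$ or $H^2$ with the
weight $\ex^{\eta e\cdot x}$, Plancherel's identity gives the operator bounds
\begin{equation}\label{semigroup}
\|\ex^{t\Lambda}\|\le\ex^{\omega(\eta)t},\qquad
\|Q\ex^{t\Lambda}\|\le C(1+\eta^4+t^{-2/3})\ex^{\omega(\eta)t}.
\end{equation}

The initial data are compactly supported, with $u_0\in H^2$ or $\phi_0\in H^3$.
By \eqref{semigroup} and the contraction principle there is a unique maximal
solution, which continues as long as $\|v\|_{H^2}$ stays bounded. It is smooth
for $t>0$, its energy does not increase, and all its exponentially weighted
norms are bounded on compact time intervals.

\subsection{The main results}

We consider three properties of a solution.
\begin{enumerate}
\item[(B)] It is global, and for each $j$ the norm $\|v(t)\|_{H^j}$ grows at most
polynomially as $t\to\infty$.
\item[(U)] For every $c>c_*$, $\ \sup_{|x|\ge ct}|v(x,t)|\to0$ as $t\to\infty$.
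\item[(S)] For every $\kappa>0$, all sufficiently large $T$ and every $e$, there
is a point $(x,t)$ with
\[
|x-c_*Te|+|t-T|\le\kappa T\qquad\text{and}\qquad|v(x,t)|\ge\delta_0 .
\]
\end{enumerate}
Here $\delta_0>0$ depends only on the equation, $\varepsilon$ and $d$. It does
not depend on the initial datum or on $\kappa$.

\begin{thm}\label{thm:SH}
Let $d\in\{1,2,3\}$ and $\varepsilon>0$. For every nonzero compactly supported
$u_0\in H^2(\R^d)$, the solution of \eqref{SH} satisfies \textup{(B)},
\textup{(U)} and \textup{(S)}.
\end{thm}

\begin{defi}\label{def:edge}
The datum $\phi_0$ has a \emph{regular edge} if there are $e$, $x_0$, $R>0$,
$\sigma_0>0$, an integer $m\ge3$ and a smooth function $\psi$ with
$\psi(x_0+Re)\ne0$, such that
\[
\phi_0(x)=\psi(x)\,(R^2-|x-x_0|^2)_+^m\qquad\text{for }\ e\cdot(x-x_0)>R-\sigma_0 .
\]
\end{defi}

This condition concerns one extreme point of the support, and it does not
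restrict the size of $\phi_0$. Any compactly supported datum acquires a regular
edge when an arbitrarily small bump is added next to its support. Such data are
therefore dense in $H^3$.

\begin{thm}\label{thm:SPFC}
Let $d\in\{2,3\}$, and let $\phi_0\in H^3(\R^d)$ be compactly supported with a
regular edge.

\textup{(a)} For every $\varepsilon\in(0,1)$ the solution of \eqref{SPFC}
satisfies \textup{(B)}, and \textup{(U)} implies \textup{(S)}. In particular,
\[
\limsup_{t\to\infty}\ \sup_{|x|\ge ct}|\nabla\phi(x,t)|>0
\qquad\text{for every }c<c_* .
\]

\textup{(b)} There is an absolute constant $\varepsilon_0>0$ such that
\textup{(U)} and \textup{(S)} hold for $\varepsilon\le\varepsilon_0$.
\end{thm}

\begin{cor}\label{cor:shape}
In the setting of Theorem~\ref{thm:SH} or Theorem~\ref{thm:SPFC}\textup{(b)}, let
$0<\delta\le\delta_0$ and
\[
\Omega_\delta(T)=\{x:\ |v(x,t)|\ge\delta\ \text{for some }t\le T\}.
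\]
Then $\Omega_\delta(T)/T$ converges to the ball $\{|x|\le c_*\}$ in the Hausdorff
distance as $T\to\infty$.
\end{cor}

\begin{proof}
By (U), $\Omega_\delta(T)\subset\{|x|\le cT\}$ for each $c>c_*$ and large $T$.
For $0<s<1$, property (S) at time $sT$ gives a point of $\Omega_\delta(T)$ within
$o(T)$ of $sc_*Te$. The ball is compact, so finitely many pairs $(s,e)$ suffice
for any given accuracy.
\end{proof}

\section{Global bounds and the upper estimate for the speed}\label{sec:upper}

We first note that a polynomial bound for $\|v\|_{H^1}$ on the maximal interval
implies (B). Indeed, $\|F(v)\|_2\le C\|v\|_{H^1}^3$, and $Q\ex^{t\Lambda}$ maps
$H^s$ to $H^{s+7/4}$ with norm at most $Ct^{-23/24}$ for $t\le1$. Duhamel's
formula over intervals of length at most one thus bounds $v$ in $H^{7/4}$. Since
$H^s$ is an algebra for $s>3/2$, the step can be repeated.

\subsection{The Swift--Hohenberg equation}

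The next statement is essentially that of \cite{collet02}.

\begin{prop}\label{prop:SHupper}
The solution of \eqref{SH} satisfies \textup{(B)} and \textup{(U)}.
\end{prop}

\begin{proof}
The cubic term has a favorable sign, so $w=\ex^{\eta_*e\cdot x}u$ satisfies
$\frac12\frac{d}{dt}\|w\|_2^2\le c_*\eta_*\|w\|_2^2$. Taking $e=x/|x|$ gives
\begin{equation}\label{SHlocal}
\|u(t)\|_{L^2(B(x,1))}\le C\ex^{-\eta_*(|x|-c_*t)} .
\end{equation}
Splitting at $|x|=2c_*t$, we get $\|u\|_2^2\le C+C(1+t)^{d/2}\|u\|_4^2$. Together
with $\frac12\frac d{dt}\|u\|_2^2\le\varepsilon\|u\|_2^2-\|u\|_4^4$, this yields
$\|u\|_2^2\le C(1+t)^d$. Since
$E_{\rm pfc}(u)\ge c\|u\|_{H^2}^2-C\|u\|_2^2$, property (B) follows.
Interpolation between (B) and \eqref{SHlocal} gives (U).
\end{proof}

\subsection{A weighted $H^{-1}$ estimate for the SPFC equation}

Weighted $H^{-1}$ estimates were used for the Cahn--Hilliard equation in
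\cite{pennant13}. We need a version that isolates the long waves. For
$0<\nu\le\nu_0$, let $\rho$ be one of the weights
\[
\rho=\ex^{\nu e\cdot x}\qquad\text{or}\qquad\rho=(1+\nu^2|x-x_0|^2)^{-2}.
\]
Both satisfy $|\partial^\alpha\rho|\le C_\alpha\nu^{|\alpha|}\rho$. Let $q$ be a
real polynomial of degree at most two, with $q(0)=1$ and coefficients bounded by
$3$. We set $\beta=\beta_0\nu$, $\ell=(K\nu)^{-1}$ and
\[
w=\rho\phi,\qquad U=(\beta^2-\Delta)^{-1}w,\qquad y=(w,U),\qquad
\Pi=q(\Delta)\ex^{2\ell^2\Delta}.
\]
We choose $\beta_0$ large, then $K$ large, and then $\nu_0$ small; in particular
$\beta\le1\le\ell$. These constants, and those in the next lemma, depend only on
a lower bound for $a$.

\begin{lem}\label{lem:weighted}
We have
\begin{equation}\label{w1}
\frac12y'\le(\rho\Lambda\phi,U)-\frac12\int\rho^2|v|^4+C\nu^4\int\rho^2|\Pi\phi|^4 .
\end{equation}
For $q=1$ we also have
\begin{equation}\label{w2}
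y'+c\|w\|_{H^2}^2+\int\rho^2|v|^4\le
C\Big(\|\nabla w\|_2^2+\|\rho\Pi\phi\|_2^2+\nu^4\int\rho^2|\Pi\phi|^4\Big).
\end{equation}
\end{lem}

\begin{proof}
Testing \eqref{SPFC} with $\rho U$ gives
$\frac12y'=(\rho\Lambda\phi,U)+(F(v),\nabla\Delta(\rho U))$. Since
$\Delta U=\beta^2U-w$,
\[
|\nabla\Delta(\rho U)+\rho^2v|\le C\nu\rho X,\qquad
X=|D^2U|+\nu|\nabla U|+\nu^2|U|+|w| .
\]
Apply the $L^4$ elliptic estimate for $\beta^2-\Delta$ to $\rho^{-1/2}U$. The
commutator is absorbed if $\beta_0$ is large, and we obtain
$\|\rho^{-1/2}X\|_4\le C\|\rho^{1/2}\phi\|_4$. The kernel of $\Pi$ has integral
one and Gaussian decay on the scale $\ell\le1/\nu$. Writing
$\phi(x)-\phi(x-x')=\int_0^1x'\cdot v(x-sx')\,ds$, we find
$\|\rho^{1/2}(\phi-\Pi\phi)\|_4\le C\ell\|\rho^{1/2}v\|_4$. H\"older's inequality
now gives
\[
(F(v),\nabla\Delta(\rho U))\le-\|\rho^{1/2}v\|_4^4
+C\|\rho^{1/2}v\|_4^3\big(K^{-1}\|\rho^{1/2}v\|_4+\nu\|\rho^{1/2}\Pi\phi\|_4\big),
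\]
with $C$ independent of $K$. This proves \eqref{w1} for large $K$.

For \eqref{w2}, write $\Lambda=\Delta L$ with $L=a+2\Delta+\Delta^2$, and
\[
\Delta(\rho U)=-\rho(w-Z),\qquad
Z=\beta^2U+2\rho^{-1}\nabla\rho\cdot\nabla U+\rho^{-1}(\Delta\rho)U .
\]
By Plancherel's identity, $\|Z\|_{H^2}\le C\nu(y^{1/2}+\|w\|_{H^1})$. The
operator $\rho L\rho^{-1}-L$ has order three and coefficients $O(\nu)$, and
$(Lw,w)\ge c\|w\|_{H^2}^2-C\|\nabla w\|_2^2$. For small $\nu_0$, therefore,
\[
(\rho\Lambda\phi,U)=-(\rho L\rho^{-1}w,w-Z)
\le-c\|w\|_{H^2}^2+C\|\nabla w\|_2^2+C\nu^2y,
\]
again with constants independent of $K$. For $q=1$ we have
$\phi-\Pi\phi=\nabla\cdot f$ with $f=-\int_0^{2\ell^2}\nabla\ex^{s\Delta}\phi\,ds$,
and $\|\rho f\|_2\le C\ell\|w\|_2$. Thus
$\nu^2y\le C\|\rho\Pi\phi\|_2^2+CK^{-2}\|w\|_2^2$. The last term is absorbed for
large $K$, and \eqref{w2} follows.
\end{proof}

\begin{prop}\label{prop:low}
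Let $0<\varepsilon<1$ and let $\phi_0\in H^3$ be compactly supported. Then
\textup{(B)} holds. Moreover, for each $\nu\le\nu_0$,
\begin{equation}\label{low}
B_\nu(t):=\|\ex^{\ell^2\Delta}\phi(t)\|_\infty\le1/\nu
\qquad\text{for all large }t .
\end{equation}
\end{prop}

\begin{proof}
Let $N_\nu(t)$ be the supremum over $x_0$ of the mean of $|v|^4$ on
$B(x_0,1/\nu)\times(t-\nu^{-2},t)$, where $v=0$ for negative times. Use
\eqref{w2} with the algebraic weight, and note that $\|w\|_2^2\ge\beta^2y$ and
$\|\nabla w\|_2^2\le2\|\rho v\|_2^2+C\nu^2\|w\|_2^2$. Whenever
$B_\nu(t)\le1/\nu$, we obtain
\begin{equation}\label{uloc}
y'+c\nu^2y+\frac12\int\rho^2|v|^4\le C\nu^{-2}\int\rho^2 .
\end{equation}
Next write \eqref{SPFC} as
$\partial_t\phi=a\Delta\phi+\Delta\nabla\cdot(2v+\Delta v-F(v))$, and apply
$\ex^{\ell^2\Delta}$ to Duhamel's formula for the heat equation. At time lags
between $j\nu^{-2}$ and $(j+1)\nu^{-2}$, the kernels acting on $v$ and $F(v)$ are
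bounded by $Cr^{-3-d}\ex^{-c|x|^2/r^2}$ with $r=(1+j)^{1/2}/\nu$. Hence
\begin{equation}\label{lowduhamel}
B_\nu(t)\le\|\ex^{at\Delta}\phi_0\|_\infty
+C\nu\sum_{j\ge0}(1+j)^{-3/2}\big(1+N_\nu(t-j\nu^{-2})\big)^{3/4}.
\end{equation}
The constants in \eqref{uloc} and \eqref{lowduhamel} do not depend on $\nu$ or
$\phi_0$.

First let $\nu$ be so small that $\|\phi_0\|_\infty\le1/(2\nu)$. As long as
$B_\nu\le1/\nu$, \eqref{uloc} gives $y\le C\nu^{-4}\int\rho^2$ and
$N_\nu\le C\nu^{-2}$. Then \eqref{lowduhamel} gives
$B_\nu\le1/(2\nu)+C\nu^{-1/2}\le3/(4\nu)$, provided $\nu_0$ is small. By
continuity these bounds hold on the whole maximal interval.

Keep this $\nu$, and use \eqref{w2} with the exponential weight. Its right side
is at most $\frac c2\|w\|_{H^2}^2+C_\nu y$, so $y\le C\ex^{Ct}$. Combining the two
weights, the $H^{-1}$ norm of $\phi(t)$ localized to $B(x,1)$ is at most
$C\min(1,\ex^{Ct-\nu|x|})$. Consequently $\|\phi\|_{H^{-1}}^2\le C(1+t)^d$. Since
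$E_{\rm spfc}(\phi)\ge c\|\phi\|_{H^2}^2-C\|\phi\|_{H^{-1}}^2$, we obtain (B).

Finally, suppose that \eqref{low} holds for some $\nu$, and let
$\nu\le\nu'\le\min(2\nu,\nu_0)$. By \eqref{uloc}, $N_\nu\le C\nu^{-2}$ for large
$t$, with $C$ independent of $\phi_0$. By a covering, the same is true of
$N_{\nu'}$. The function $N_{\nu'}$ is bounded for all times, and
$\|\ex^{at\Delta}\phi_0\|_\infty\to0$. So \eqref{lowduhamel} gives
$\limsup B_{\nu'}\le C\nu^{-1/2}<1/\nu'$. Finitely many such steps reach $\nu_0$.
\end{proof}

\subsection{The sharp upper estimate near onset}

\begin{prop}\label{prop:SPFCupper}
There is an absolute constant $\varepsilon_0>0$ such that \textup{(U)} holds for
$\varepsilon\le\varepsilon_0$ and every compactly supported $\phi_0\in H^3$.
\end{prop}

\begin{proof}
For small $\varepsilon$ we may take $\nu=\eta_*$, $\rho=\ex^{\eta_*e\cdot x}$ and
$q=q_*$ in \eqref{w1}. By \eqref{low},
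$\|\Pi\phi\|_\infty\le CB_\nu\le C/\eta_*$ for large $t$. The last term of
\eqref{w1} is then at most $C\eta_*^2\|\rho\Pi\phi\|_2^2$. With
$z=\eta_*e+\ii k$, Plancherel's identity gives
\[
\frac12y'\le\omega(\eta_*)y-\int\Big\{
\frac{\omega(\eta_*)-\re\lambda(z)}{\beta^2+|k|^2}
-C\eta_*^2|q_*(z\cdot z)|^2\ex^{-4|k|^2/(K\eta_*)^2}\Big\}|\hat w(k)|^2dk .
\]
By \eqref{gap}, the expression in braces is nonnegative for every $k$ when
$\varepsilon$ is small. For $|k|\le c_0$ its first term is bounded below and its
second term is $O(\eta_*^2)$. For $|k|\ge c_0$ we cancel $|q_*|^2$ and use the
Gaussian factor. Therefore $y\le C\ex^{2c_*\eta_*t}$, uniformly in $e$. The
$H^{-1}$ norm of $\phi(t)$ localized to $B(x,1)$ is thus at most
$C\ex^{-\eta_*(|x|-c_*t)}$, and interpolation with (B) gives (U).
\end{proof}

\begin{rem}
The linear damping $\omega(\eta_*)-\re\lambda$ vanishes at the critical
frequencies $\pm k(\eta_*)e$. The factor $q_*$ makes the filter $\Pi$ vanish
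there too. Without it, the argument would leave a small positive error in the
speed.
\end{rem}

\section{The leading edge}\label{sec:edge}

In this section and the next, $v$ solves either equation and satisfies (B) and
(U). Constants may depend on the solution unless stated otherwise.

\subsection{A few preliminary estimates}

Set $\bar\omega(\eta)=c_*\eta$ for $\eta\le\eta_*$ and
$\bar\omega(\eta)=\omega(\eta)$ for $\eta\ge\eta_*$, and let
$g(\eta)=3\bar\omega(\eta/3)$. Proposition~\ref{prop:symbol}(i) shows that
\begin{equation}\label{g}
g(\eta)=c_*\eta\quad(\eta\le3\eta_*),\qquad
g(\eta)<\omega(\eta)\quad(\eta>\eta_*).
\end{equation}

\begin{lem}\label{lem:growth}
For all $\eta>0$ and $\gamma>0$,
\begin{equation}\label{growth}
[v(t)]_\eta\le C\ex^{(\bar\omega(\eta)+\gamma)t},\qquad
|v(x,t)|\le C\ex^{(\bar\omega(\eta)+\gamma)t-\eta|x|},
\end{equation}
where $C$ is locally uniform in $\eta$. For SPFC there is also a constant $C$
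such that
\begin{equation}\label{growth2}
[v(t)]_\eta\le\ex^{C\eta}\ex^{(\omega(\eta)+\eta^5)t}
\qquad\text{for all }\eta\ge\eta_* .
\end{equation}
\end{lem}

\begin{proof}
Split space at $|x|=(c_*+\gamma/\eta_*)t$. By (U) and (B), as $t\to\infty$,
\[
\|\ex^{\eta_*e\cdot x}F(v)\|_2\le o(1)\|\ex^{\eta_*e\cdot x}v\|_2
+C\ex^{(c_*\eta_*+2\gamma)t}.
\]
Duhamel's formula from a large time, with \eqref{semigroup}, gives
$\|\ex^{\eta_*e\cdot x}v\|_2\le C\ex^{(c_*\eta_*+2\gamma)t}$ uniformly in $e$.
Here $\gamma$ is arbitrary. Interpolating with (B) on unit balls, we get
\[
\|v(t)\|_{H^2(B(x,1))}\le C\ex^{\gamma t}\min\big(1,\ex^{-\eta'(|x|-c_*t)}\big)
\qquad\text{for all }\eta'<\eta_*,\ \gamma>0 .
\]
Summation proves the first bound in \eqref{growth} for $\eta<\eta_*$. If that
bound holds at $\eta/3$ and $\eta\ge\eta_*$, then \eqref{algebra} gives
$[F(v)]_\eta\le C\ex^{(g(\eta)+3\gamma)t}$. Since $g(\eta)\le\omega(\eta)$,
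Duhamel's formula gives the bound at $\eta$. All $\eta$ are reached by induction.
Local uniformity holds because the norm at $\eta$ is controlled by the norms at
any $\eta_1<\eta<\eta_2$. The pointwise bound follows from $H^2\subset L^\infty$.

For \eqref{growth2}, let
$M(\eta)=\sup_t\ex^{-(\omega(\eta)+\eta^5)t}[v(t)]_\eta$. It is bounded on
$[\eta_*,3\eta_*]$. The integral
\begin{equation}\label{integral}
\int_0^\infty(1+\eta^4+t^{-2/3})\ex^{-\eta^5t}\,dt
\end{equation}
is bounded for $\eta\ge\eta_*$ and tends to zero as $\eta\to\infty$. Thus
$M(\eta)\le[v_0]_\eta+CM(\eta/3)^3$ for $\eta\ge3\eta_*$. Compact support gives
$[v_0]_\eta\le\ex^{C\eta}$, and iteration yields $\log M(\eta)\le C\eta$.
\end{proof}

By \eqref{ode}, \eqref{algebra} and \eqref{growth}, the \emph{leading edge
amplitude}
\begin{equation}\label{A}
A(z)=\lim_{t\to\infty}\ex^{-\lambda(z)t}V(z,t)
=V(z,0)+\int_0^\infty\ex^{-\lambda(z)t}Q(z)\hat F(z,t)\,dt
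\end{equation}
is holomorphic on the open set
$G=\{z\in\C^d:|\re z|>\eta_*,\ \re\lambda(z)>g(|\re z|)\}$. By \eqref{g}, $G$
contains the ridge
\[
\mathcal R=\{(\eta+\ii k(\eta))e:\ \eta>\eta_*,\ |e|=1\}.
\]
The ridge is connected if $d\ge2$, and consists of two curves if $d=1$. We call
$v$ \emph{nondegenerate} if $A$ does not vanish identically in a neighborhood of
any point of $\mathcal R$. By the identity theorem, it suffices to check this at
one point of each component.

\begin{lem}\label{lem:tail}
Let $v$ be nondegenerate. For every $e$, every $\gamma>0$ and all large $t$,
there is a point $x$ with $|e\cdot x-c_*t|\le\gamma t$ and
$|v(x,t)|\ge\ex^{-2\eta_*\gamma t}$.
\end{lem}

\begin{proof}
Let $\eta=\eta_*+s$, with $0<s<\eta_*$ small. A holomorphic function that
vanishes on an open subset of $\eta e+\ii\R^d$ vanishes near that subset. So
there is $z\in G$ with $\re z=\eta e$ and $A(z)\ne0$. Since
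$\re\lambda(z)>g(\eta)=c_*\eta$, \eqref{A} implies
\[
\int\ex^{\eta(e\cdot x-c_*t)}|v(x,t)|\,dx\ge\ex^{-c_*\eta t}|V(z,t)|\to\infty .
\]
The minimality of $\eta_*$ gives $\omega(\eta_*+2s)-c_*(\eta_*+2s)\le Cs^2$. By
\eqref{growth} at $\eta_*+2s$, the integrand is at most
$C_s\exp(-s(|x|-c_*t)+Cs^2t)$. Fix $s$ with $Cs<\gamma$. Then the region
$|x|\ge(c_*+\gamma)t$ contributes $o(1)$. By (B), so does the region where
$|x|\le(c_*+\gamma)t$ and $e\cdot x\le(c_*-\gamma)t$. The remaining region has
volume $O(t^d)$, and the weight on it is at most $\ex^{\eta\gamma t}$. Since
$\eta<2\eta_*$, the assertion follows.
\end{proof}

\subsection{The amplitude does not vanish}

The next argument is a form of unique continuation from infinity, in the spirit
of the complex analytic method of Bourgain \cite{bourgain97} for dispersive
equations.

\begin{prop}\label{prop:SHnondeg}
For SH, the solution is nondegenerate whenever $u_0\ne0$.
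\end{prop}

\begin{proof}
Suppose that $A$ vanishes near a point of $\mathcal R$ with direction $e_0$. Let
$\Sigma$ be the unit sphere if $d\ge2$, and $\Sigma=\{e_0\}$ if $d=1$. By the
identity theorem and the relation $A(\bar z)=\overline{A(z)}$, the function $A$
vanishes near all points $(\eta\pm\ii k(\eta))e$ with $\eta>\eta_*$ and
$e\in\Sigma$.

Let $I_j=(3^j\eta_*,2\cdot3^j\eta_*)$. We claim that
\begin{equation}\label{induction}
[u(t)]_{\eta,e}\le M_j\ex^{\gamma_jt}\quad(\eta\in I_j,\ e\in\Sigma,\ t\ge0),
\qquad\gamma_j+\log M_j\le C3^j .
\end{equation}
For $j=0$ the first bound follows from \eqref{growth}, with some
$\gamma_0\ge\varepsilon$ and $M_0\ge1$. Assume it for $j$. By \eqref{algebra},
for $\eta\in I_{j+1}$ and $e\in\Sigma$,
\[
[F(u)]_{\eta,e}+\|\ex^{\eta e\cdot x}F(u)\|_1\le CM_j^3\ex^{3\gamma_jt}.
\]
The right side of \eqref{A} is therefore holomorphic on the set where
$\re z\in I_{j+1}\Sigma$ and $\re\lambda(z)>3\gamma_j$. By
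Proposition~\ref{prop:symbol}(ii), each point of this set is joined within it to
a point $(\eta\pm\ii k(\eta))e$. So this function vanishes on the whole set.

For $z=\eta e+\ii k$ with $\re\lambda(z)>3\gamma_j+1$ we thus have
\[
V(z,t)=-\int_t^\infty\ex^{\lambda(z)(t-s)}Q(z)\hat F(z,s)\,ds .
\]
For all other $k$ we solve \eqref{ode} forward from $t=0$. Recall that $Q=-1$.
Plancherel's identity and Minkowski's inequality give
\[
[u(t)]_{\eta,e}\le C\big([u_0]_{\eta}+M_j^3\big)\ex^{(3\gamma_j+1)t}.
\]
We may therefore take $\gamma_{j+1}=3\gamma_j+1$ and
$M_{j+1}=C(\ex^{C3^j}+M_j^3)$, with $C$ independent of $j$. These recursions give
the second bound in \eqref{induction}.

It follows that $|u(x,t)|\le C\exp\big(3^j(C(1+t)-\eta_*e_0\cdot x)\big)$ for
$e_0\cdot x\ge0$. Letting $j\to\infty$, we see that $u(\cdot,t)$ vanishes in a
half space. On the other hand, $u(\cdot,t)$ is real analytic for small $t>0$.
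Indeed, as in \cite{foias89}, the local contraction argument also works in the
norm $\sup_t\|\ex^{t|D|}u(t)\|_{H^2}$, since this is an algebra norm and
$|k|+P(-|k|^2)$ is bounded above. Hence $u(t)=0$ for small $t>0$, and $u_0=0$.
\end{proof}

\begin{prop}\label{prop:SPFCnondeg}
For SPFC with $d\ge2$, the solution is nondegenerate if $\phi_0$ has a regular
edge.
\end{prop}

\begin{proof}
Take $e$, $x_0$, $R$, $m$ from Definition~\ref{def:edge}, and let
$z=(\eta+\ii k(\eta))e$ with $\eta$ large. Then $|z|\le C\eta$,
$|Q(z)|\le C\eta^4$ and $\re\lambda(z)=\omega(\eta)$.

For $t\le1$ we have $\|v\|_\infty\le C$. Since \eqref{integral} tends to zero,
Duhamel's formula gives
\[
\|\ex^{\eta e\cdot x/2}v(t)\|_2\le2\ex^{(\omega(\eta/2)+\eta^5)t}
\|\ex^{\eta e\cdot x/2}v_0\|_2\qquad(t\le1).
\]
On this interval we use $|\hat F(z,t)|\le C\|\ex^{\eta e\cdot x/2}v\|_2^2$. For
$t\ge1$, \eqref{algebra} and \eqref{growth2} give
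$|\hat F(z,t)|\le\ex^{C\eta}\ex^{(3\omega(\eta/3)+\eta^5)t}$. Both
$\omega(\eta)-2\omega(\eta/2)$ and $\omega(\eta)-3\omega(\eta/3)$ are at least
$c\eta^6$. Therefore
\begin{equation}\label{Aapprox}
|A(z)-V(z,0)|\le C\eta^{-2}\int\ex^{\eta e\cdot x}|v_0|^2dx+\ex^{C\eta-c\eta^6}.
\end{equation}

Put $H=e\cdot x_0+R$. As $\sigma\downarrow0$, the integral of $\phi_0$ over the
hyperplane $e\cdot x=H-\sigma$ equals
$\sigma^{m+(d-1)/2}\big(c_1\psi(x_0+Re)+O(\sigma^{1/2})\big)$, with $c_1>0$. We
take the Laplace transform in $\sigma$ and use
$V(z,0)=-z\int\ex^{z\cdot x}\phi_0\,dx$. A similar computation applies to
$|v_0|^2$. This gives
\[
|V(z,0)|\ge c\,\ex^{\eta H}\eta^{1-m-(d+1)/2},\qquad
\int\ex^{\eta e\cdot x}|v_0|^2dx\le C\ex^{\eta H}\eta^{2-2m-(d+1)/2}.
\]
By \eqref{Aapprox}, $A(z)\ne0$ for large $\eta$. The ridge is connected, so $v$
is nondegenerate.
\end{proof}

\section{The lower estimate for the speed}\label{sec:lower}

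By rotation we may work with $e=e_1$. In this section $\eta=\eta_*/2$ and
$I=[\eta,3\eta/2]$.

\subsection{A linear estimate in a moving frame}

The following lemma concerns the linear equation with a given source $f$. The
function $h$ in its proof plays the role of the cutoffs with controlled
derivatives of Ehrenpreis and H\"ormander \cite{hormander}.

\begin{lem}\label{lem:linear}
There are $b\in(0,1]$ and $C_1\ge1$, depending only on $P$, $Q$ and $d$, with the
following property. Let $|c-c_*|\le b$ and $0<\theta\le1$, and let $n\ge C_1$ be
an integer. Suppose that
\[
\partial_sv=(\Lambda+c\,\partial_{y_1})v+Qf\qquad\text{on }\R^d\times[-n,n],
\]
with $v$ and $f$ smooth, and that for every $\eta'\in I$,
\begin{equation}\label{hyp}
\ex^{\eta y_1}|v|\le\ex^{bs^2/n},\qquad
\ex^{\eta'y_1}|f|\le\theta\ex^{bs^2/n},\qquad
\ex^{\eta'y_1}|v|\le\ex^{bn}.
\end{equation}
Then $|v(0,0)|\le\frac12+C_1\theta$.
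\end{lem}

\begin{proof}
\emph{Step 1: mollification.} Let
\[
h(s)=\cos^n(rs/n),
\]
where $r\in(0,1]$ is chosen below and $b\le r^2/4$. On $[-n,n]$ we have
$\cos(rs/n)>1/2$, so the $i$-th derivative of $\cos(rs/n)$ is at most
$(2r/n)^i\cos(rs/n)$ in absolute value. By the Leibniz rule and the inequality
$\cos x\le\ex^{-x^2/2}$ for $|x|\le1$,
\begin{equation}\label{h}
|h^{(i)}|\le(2r)^ih\quad(i\ge0),\qquad0<h(s)\le\ex^{-r^2s^2/(2n)}.
\end{equation}
Thus $|hv|\le\ex^{-\eta y_1}$. The order of $Q$ is smaller than that of
$\Lambda$. Hence Duhamel's formula for $\ex^{\eta y_1}v$ on $[-2,2]$, with the
usual $L^1$ bounds for derivatives of the parabolic kernel, shows that $hv$ is
H\"older continuous near the origin. The H\"older norm is bounded independently
of $r$, $b$, $n$, $\theta$ and $c$.

Write $y=(y_1,y')$. Let $\chi(\tau,l)$ be a smooth compactly supported function
on $\R\times\R^{d-1}$ with $\chi(0)=1$, and define
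\begin{equation}\label{Phi}
\Phi(y,s)=\frac1{\ii(2\pi)^{d+1}}\iint\int_{\re z=0}
\chi\Big(\frac\tau R,\frac lR\Big)\ex^{z^2/R^2}
\ex^{zy_1+\ii l\cdot y'-\ii\tau s}\,dz\,dl\,d\tau .
\end{equation}
As $R\to\infty$ this is an approximate identity, and it is Gaussian in $y_1$.
Since $h(0)=1$, we can fix $R$, independently of $r$, $b$ and $n$, so that
\begin{equation}\label{moll}
\Big|v(0,0)-\int_{-n}^n\!\int\Phi hv\,dy\,ds\Big|\le\frac14 .
\end{equation}

\emph{Step 2: choice of contours.} The adjoint operator
$\mathcal P^*=-\partial_s-\Lambda+c\,\partial_{y_1}$ multiplies
$\ex^{zy_1+\ii l\cdot y'-\ii\tau s}$ by
\[
p=\ii\tau-P(z^2-|l|^2)+cz .
\]
For fixed $(\tau,l)$ and $c=c_*$, this polynomial in $z$ has finitely many zeros.
So some line $\re z=\eta'\in I$ contains none of them. Its leading coefficient is
$\pm1$, so $|p|$ stays bounded below on that line for nearby $(\tau,l,c)$. By
compactness, $\chi(\cdot/R)$ is a finite sum of smooth functions $\chi_j$ with the
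following property. There are $\eta_j\in I$ and $p_0,b_0>0$ such that
$|p|\ge p_0$ whenever $(\tau,l)\in\operatorname{supp}\chi_j$, $\re z=\eta_j$ and
$|c-c_*|\le b_0$.

For $i\ge0$, let $\Phi_{j,i}$ be the integral \eqref{Phi} with $\chi(\cdot/R)$
replaced by $\chi_jp^{-i}$ and with the contour $\re z=\eta_j$. Then
$\mathcal P^*\Phi_{j,i+1}=\Phi_{j,i}$, and $\sum_j\Phi_{j,0}=\Phi$ by Cauchy's
theorem. A fixed number of derivatives of $p^{-i}$ costs only a power of $i$ and
a power of $|z|$. Integration by parts in $(z,l,\tau)$ therefore gives
\begin{equation}\label{kernels}
|\partial^\alpha\Phi_{j,i}(y,s)|\le C_0^{\,i+1}\ex^{\eta_jy_1}(1+|y|+|s|)^{-d-2},
\qquad|\alpha|\le6,
\end{equation}
where $C_0\ge1$ does not depend on $i$, $r$ or $n$.

\emph{Step 3: an exact test function.} Fix $r=1/(4C_0)$ and
$b=\min(b_0,r^2/4)$, and put
\[
E_j=\sum_{i\ge0}\Phi_{j,i+1}\,h^{(i)}.
\]
By \eqref{h} and \eqref{kernels}, the series converges on $|s|\le n$, and $E_j$
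and its derivatives of order at most six are bounded by
$Ch(s)\ex^{\eta_jy_1}(1+|y|+|s|)^{-d-2}$. The identity
\[
\mathcal P^*\big(\Phi_{j,i+1}h^{(i)}\big)=\Phi_{j,i}h^{(i)}-\Phi_{j,i+1}h^{(i+1)}
\]
telescopes to $\mathcal P^*E_j=\Phi_{j,0}h$. We test the equation for $v$ with
$E_j$; the integrations by parts are justified by these bounds and \eqref{hyp}.
We obtain
\[
\int_{-n}^n\!\int\Phi_{j,0}hv=\int_{-n}^n\!\int(Q^*E_j)f
-\Big[\int E_jv\,dy\Big]_{s=-n}^{s=n}.
\]
The first term on the right is at most $C\theta$, because
$h\,\ex^{bs^2/n}\le1$. The second is at most
$Ch(n)\ex^{bn}\le C\ex^{-r^2n/4}$. Summing over $j$ and using \eqref{moll}, we
get $|v(0,0)|\le\frac14+C\theta+C\ex^{-r^2n/4}$, which proves the lemma.
\end{proof}

\subsection{Proof of the main theorems}

\begin{prop}\label{prop:S}
A nondegenerate solution with properties \textup{(B)} and \textup{(U)} satisfies
\textup{(S)}, with $\delta_0=(4C_1)^{-1/2}$.
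\end{prop}

\begin{proof}
Fix $0<\kappa\le b/2$, write $\xi=x_1-c_*t$, and let
\[
D_T=\{(x,t):\ |t-T|\le\kappa T,\ \xi\ge-\kappa T\}.
\]
We claim that $\sup_{D_T}|v|>\delta_0$ for all large $T$. Suppose instead that
$|v|\le\delta_0$ on $D_T$ along a sequence $T\to\infty$. As in the usual point
selection arguments (compare \cite{polacik07}), choose $(x^0,t_0)\in D_T$ that
maximizes
\[
|v(x,t)|\exp\big(\eta\xi-(t-T)^2/T\big).
\]
The maximum exists by \eqref{growth}, and it is at least $\ex^{-o(T)}$ by
Lemma~\ref{lem:tail}. Moreover, \eqref{growth} gives
\begin{equation}\label{apriori}
\ex^{\eta'\xi}|v|\le\ex^{o(T)}\qquad(\eta'\in I,\ t\le2T,\ x\in\R^d).
\end{equation}
Let $\mu=|v(x^0,t_0)|\le\delta_0$, and let $\xi_0$ be the value of $\xi$ at this
point. Estimate \eqref{apriori} with $\eta'=\eta$ gives $t_0-T=o(T)$. We also have
$\mu\ex^{\eta\xi_0}\ge\ex^{-o(T)}$. Together with $\mu\le\delta_0$ and
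\eqref{apriori} for $\eta'=3\eta/2$, this gives
\[
\xi_0=o(T),\qquad\mu\ge\ex^{-o(T)} .
\]

Introduce the coordinates
\[
s=t-t_0,\qquad y=x-x^0-cse_1,\qquad c=c_*+\frac{2(t_0-T)}{\eta T}=c_*+o(1),
\]
and let $n=\lfloor\kappa T/2\rfloor$. For $|s|\le n$ we have $\xi=y_1+o(T)$. The
set $\{|s|\le n,\ y_1\ge-n\}$ thus lies in $D_T$. By the choice of $c$, the
maximality of $(x^0,t_0)$ says that on this set
\[
|v|\le\mu\,\ex^{-\eta y_1+s^2/T}.
\]
For $\eta'\in I$ put $\alpha=\eta'/\eta\in[1,3/2]$. On the same set,
\[
|F(v)|\le\delta_0^{3-\alpha}|v|^\alpha
\le\delta_0^{3-\alpha}\mu^\alpha\ex^{-\eta'y_1+2s^2/T}
\le\delta_0^2\,\mu\,\ex^{-\eta'y_1+2s^2/T}.
\]
Both estimates also hold for $y_1<-n$. Indeed, (B) gives there
$\ex^{\eta'y_1}(|v|+|F(v)|)\le\ex^{-\eta n+o(T)}\le\delta_0^2\mu$. Finally,
$2/T\le b/n$, and \eqref{apriori} gives $\ex^{\eta'y_1}|v|/\mu\le\ex^{bn}$ for
large $T$. So Lemma~\ref{lem:linear} applies to $v/\mu$, with $f=F(v)/\mu$ and
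$\theta=\delta_0^2$. It yields $1\le\frac12+C_1\delta_0^2=\frac34$. This
contradiction proves the claim.

By (U), a point of $D_T$ at which $|v|>\delta_0$ satisfies
$|x|\le(c_*+\kappa)t$ when $T$ is large. It therefore lies within
$C\sqrt\kappa\,T$ of $(c_*Te_1,T)$. The number $\kappa$ is arbitrarily small, the
direction is arbitrary, and finitely many directions suffice for each accuracy.
This proves (S).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SH}]
Combine Propositions~\ref{prop:SHupper}, \ref{prop:SHnondeg} and \ref{prop:S}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SPFC}]
Property (B) is Proposition~\ref{prop:low}. If (U) holds, then (S) follows from
Propositions~\ref{prop:SPFCnondeg} and \ref{prop:S}. If
$\sup_{|x|\ge ct}|v|\to0$ for some $c<c_*$, then (U) holds and (S) fails, which
is impossible. This proves (a). Part (b) follows from (a) and
Proposition~\ref{prop:SPFCupper}.
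\end{proof}

\begin{rem}
The regular edge is used only in Proposition~\ref{prop:SPFCnondeg}. For the sixth
order symbol, the high superlevel sets of $\re\lambda$ have an additional
component around $k=0$. Vanishing of $A$ near the ridge does not propagate to it,
so the proof of Proposition~\ref{prop:SHnondeg} does not carry over. We do not
know whether the hypothesis can be removed.
\end{rem}

\section{Concluding remarks}\label{sec:conclusion}

We have proved the marginal stability prediction for the speed of the
Swift--Hohenberg equation, for all $\varepsilon>0$ and all nonzero compactly
supported data in $H^2$. For the SPFC equation and nuclei with a regular edge,
the same speed is a lower bound in the sense of Theorem~\ref{thm:SPFC}(a), and it
is the exact speed near onset. In the latter case the invaded region is
asymptotically a ball, whatever the symmetry of the pattern inside it. The number
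$c_*$ is thus an exact long-time value for the nonlinear problem, against which
schemes such as those of \cite{cheng19,whw} can be tested.

Several questions remain open. Our results concern the arrival of a fixed
amplitude. They do not identify the pattern behind the front or its wavenumber,
which is the other part of the prediction in \cite{dee83}, and they give no
logarithmic correction to the position. We have not computed $\varepsilon_0$, so
for the value $a=0.5$ used in \cite{whw} only Theorem~\ref{thm:SPFC}(a) is known
to apply. The conserved flow of $E_{\rm pfc}$ is not treated here.

\appendix

\section{Proof of Proposition~\ref{prop:symbol}}\label{app}

For $z=\eta e+\ii k$ put $\sigma=|k|^2$ and $\sigma_1=(k\cdot e)^2\le\sigma$. Then
$z\cdot z=X+\ii Y$ with $X=\eta^2-\sigma$ and $Y^2=4\eta^2\sigma_1$. These values
lie in the closed region to the left of the parabola
$\{(\eta+\ii t)^2:t\in\R\}$. The harmonic function $\re P$ tends to $-\infty$ at
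infinity in that region. Its maximum is therefore attained on the parabola, that
is, for $\sigma_1=\sigma$. Let $f(\sigma)$ be the value of $\re\lambda$ there.

\emph{The SH equation.} We have
$\re\lambda=\varepsilon-(1+\eta^2-\sigma)^2+4\eta^2\sigma_1$. This gives
$k(\eta)^2=1+3\eta^2$, the stated $\omega$,
$\eta_*^2=(\sqrt{1+6\varepsilon}-1)/12$ and the stated $c_*$. For
$\Gamma\ge\varepsilon$, the set of $(\sigma_1,\sigma)$ with
$0\le\sigma_1\le\sigma$ and $\re\lambda>\Gamma$ is convex, and $\sigma_1>0$ on
it. The segment from any of its points to the maximizer lifts to the required
path of frequencies. This proves (ii), and (i) for SH.

\emph{The SPFC equation.} We have $\re\lambda=X^3+2X^2+aX-(3X+2)Y^2$, so
\[
f(\sigma)=-\sigma^3+(15\eta^2+2)\sigma^2-(15\eta^4+12\eta^2+a)\sigma
+\eta^6+2\eta^4+a\eta^2 .
\]
Since $(15\eta^2+2)^2>4(15\eta^4+12\eta^2+a)$, the function $f$ exceeds $f(0)$
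somewhere on $\sigma>0$. Its maximum on $\sigma\ge0$ is thus at the larger
critical point,
\[
k(\eta)^2=\sigma_+=\tfrac13\Big(15\eta^2+2
+\sqrt{180\eta^4+24\eta^2+1+3\varepsilon}\Big).
\]
Hence $\omega=f(\sigma_+)$ is real analytic, $\omega>0$ for $\eta\ge0$, and the
limits as $\eta\to\infty$ exist and are positive. The three lines theorem,
applied to $\exp P(z^2)$ with $z\in\C$, shows that $\omega$ is convex. So the
analytic function $\eta\omega'-\omega$ increases strictly from $-\omega(0)$ to
$+\infty$, which proves (i).

For small $\varepsilon$ and $\eta$ we have $\sigma_+=1+O(\varepsilon+\eta^2)$ and
$f(1)=\varepsilon+(4-\varepsilon)\eta^2-13\eta^4+\eta^6$. Therefore
$\omega(\eta)=\varepsilon+4\eta^2+O((\varepsilon+\eta^2)^2)$ and
$\omega(\eta)\ge3\eta^2$. This gives the limits as $\varepsilon\to0$.

It remains to prove \eqref{gap}. Let $\eta=\eta_*$, fix $c_0$ small, and then
take $\varepsilon$ small. If $|k|\le c_0$, then
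\[
\re\lambda=a(\eta^2-|k|^2)+O\big((\eta^2+|k|^2)^2\big)\le2\eta^2-|k|^2/4,
\]
which gives the first case. If $|k|\ge c_0$ and $\big||k|-1\big|\ge c_0$, then
$\re\lambda\le-c$, by perturbation from the value $-|k|^2(1-|k|^2)^2$ at
$\varepsilon=\eta=0$. In this range $|q_*(z\cdot z)|\le C(1+|k|)^4$, so
\eqref{gap} holds. Finally, if $\big||k|-1\big|\le c_0$, then $3X+2\le-1/2$ and
$f''\le-1$. Consequently
\[
\omega-\re\lambda=f(\sigma_+)-f(\sigma)-4\eta^2(3X+2)(\sigma-\sigma_1)
\ge\tfrac12(\sigma-\sigma_+)^2+2\eta^2(\sigma-\sigma_1).
\]
The squared distance from $z\cdot z$ to $\{\zeta_*,\bar\zeta_*\}$ equals
$(\sigma-\sigma_+)^2+4\eta^2(\sqrt{\sigma_1}-\sqrt{\sigma_+})^2$. It is at most a
constant times the right side above, and at least $c|q_*(z\cdot z)|^2$. This
completes the proof. \qed

\end{document}
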